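\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\hE}{\widehat E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title[Central extensions of monster groups]{Coarse embeddings of central extensions of monster groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be any finitely generated group with a graphical $C'(1/100)$ presentation. We prove that some central extension of $Q$ by $\Z$ embeds coarsely in Hilbert space, with compression at least $1/2$. Since $Q$ may contain an expander, coarse embeddability does not pass to quotients by central cyclic subgroups. The exponent $1/2$ is the largest one for which this can happen. The proof rests on an ordering of the relators in the Cayley graph of $Q$, and it also shows that the free central extension of $Q$ has a bi-Lipschitz embedding in $L^1$. As an application, we obtain finitely generated groups without property A whose Hilbert compression equals $1/2$. The threshold in the theorem of Guentner and Kaminker is therefore sharp.
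\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word metric $d$. A Lipschitz map $f$ from $G$ to a Banach space is a \emph{coarse embedding} if
\[
\|f(x)-f(y)\|\ge \rho(d(x,y))\qquad\text{for all }x,y\in G,
\]
where $\rho(t)\to\infty$ as $t\to\infty$. We call $G$ \emph{coarsely embeddable} if it has such a map into a Hilbert space. The supremum of the exponents $a\ge0$ for which $\rho(t)$ can then be taken to be a positive multiple of $t^a$ is the \emph{Hilbert compression} of $G$.

Yu \cite{Yu} proved the coarse Baum--Connes conjecture for coarsely embeddable groups. He also introduced a sufficient condition for embeddability, \emph{property A}, which for groups is equivalent to exactness (see \cite{NY}; the definition is recalled in Section~\ref{MonsterSec}). A sufficiently good embedding gives property A back.

\begin{theorem}[Guentner and Kaminker \cite{GK}]\label{t:GK}
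A finitely generated group whose Hilbert compression is greater than $1/2$ has property A.
\end{theorem}

The first groups with no coarse embedding in Hilbert space were the \emph{monsters} of Gromov \cite{Gromov}, which contain expanders in a weak sense. Osajda later built monsters that contain expanders isometrically. His groups satisfy the graphical small cancellation condition $C'(\lambda)$, which is defined in Section~\ref{PrelimSec}.

\begin{theorem}[Osajda \cite{Osajda}]\label{t:Osajda}
Let $0<\lambda\le 1/6$. Consider a sequence of finite connected graphs with bounded degree, girth tending to infinity, and bounded ratio of diameter to girth. Then a subsequence has a $C'(\lambda)$ labelling by a finite set. The graphs of this subsequence embed isometrically in the Cayley graph of the group that they define.
\end{theorem}

It is natural to ask which operations on groups preserve coarse embeddability. Dadarlat and Guentner \cite{DG} showed that an extension is coarsely embeddable if its kernel is coarsely embeddable and its quotient has property A. They singled out central extensions by $\Z$ as a case that was not understood. For the Haagerup property, which is the equivariant form of coarse embeddability, the problem of comparing a group with its central quotients is raised in \cite[Chapter 7]{CCJJV}. This paper concerns the descending direction of the coarse problem: \emph{if $E$ is coarsely embeddable and $Z$ is a central subgroup, must $E/Z$ be coarsely embeddable?}

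For property A the answer is yes, by averaging over $Z$. For coarse embeddability, the closest result known to us comes from the work of Arzhantseva and Tessera \cite{AT}. They constructed a permutational wreath product of $\Z/2\Z$ with a Haagerup group $H$ that is not coarsely embeddable. It is a quotient of $(\Z/2\Z)\wr H$, which has the Haagerup property by \cite{CSV}. The kernel there is abelian, but it is neither central nor finitely generated, and the quotient contains no expander, even weakly. To our knowledge, the question for central subgroups has remained open.

We will show that the answer is no, already for $Z\cong\Z$. In fact, every monster given by Theorem~\ref{t:Osajda} with $\lambda=1/100$ is such a quotient.

\begin{theorem}\label{Main}
Let $Q$ be a graphical $C'(1/100)$ group over a finite set $S$. There is a central extension
\[
1\longrightarrow\Z\longrightarrow E\longrightarrow Q\longrightarrow1,
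\]
with $E$ generated by a lift of $S$, and a map $f:E\to\ell^2$ such that
\[
\tfrac1{50}\sqrt{d(x,y)}\le\|f(x)-f(y)\|\le d(x,y)\qquad\text{for all }x,y\in E.
\]
\end{theorem}

Write $Q=F/N$, where $F$ is the free group on $S$. The group $E$ will be a quotient of the \emph{free central extension} $\hE=F/[F,N]$, for which we prove a stronger form of embeddability.

\begin{theorem}\label{L1}
Let $Q=F/N$ be a graphical $C'(1/100)$ group over a finite set $S$. Then $F/[F,N]$, with the word metric given by $S$, embeds in $L^1$ with bi-Lipschitz distortion at most $312$.
\end{theorem}

Our starting point is that a homology cover of a graph can embed well even when the graph does not, because a path may be recorded by the flow that it defines. This idea is due to Arzhantseva, Guentner and \v Spakula \cite{AGS}, who used it to find a coarsely embeddable space of bounded geometry without property A. Ostrovskii \cite{Ostrovskii} used it to find graphs of large girth with uniformly bi-Lipschitz embeddings in $\ell^1$. Homology covers also underlie the coarsely embeddable groups without property A of \cite{AO,Osajda}. There the covers themselves serve as relators, and the embedding comes from walls. In a central extension, all translates of a relator share one group of deck transformations. We therefore construct a single vector-valued form on the whole Cayley graph of $Q$, with the same periods on all translates.

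These theorems also show that Theorem~\ref{t:GK} cannot be improved. We know of no earlier example of a finitely generated group that has positive Hilbert compression and lacks property A.

\begin{theorem}\label{Monster}
There is a finitely generated group $E$ with an infinite cyclic central subgroup $Z$ such that
\begin{enumerate}
\item $E$ is coarsely embeddable, and its Hilbert compression equals $1/2$;
\item a Cayley graph of $E/Z$ contains an expander isometrically, so $E/Z$ is not coarsely embeddable;
\item $E$ does not have property A.
\end{enumerate}
There is also a finitely generated group without property A that has a bi-Lipschitz embedding in $L^1$. On the other hand, if a finitely generated group has Hilbert compression greater than $1/2$, then all of its central quotients are coarsely embeddable.
\end{theorem}

We have not tried to optimize the constant $1/100$. The monsters used here are infinitely presented, and we make no claim about finitely presented examples.

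Section~\ref{PrelimSec} fixes notation and states the two facts from small cancellation theory that we use. In Section~\ref{OrderSec} we order the relators so that each one meets its predecessors in a small tree. This ordering yields Theorem~\ref{L1} in Section~\ref{L1Sec}. We reduce the kernel to $\Z$ and prove Theorem~\ref{Main} in Section~\ref{CyclicSec}, and we deduce Theorem~\ref{Monster} in Section~\ref{MonsterSec}.

\section{Small cancellation preliminaries}\label{PrelimSec}

We regard graphs as metric spaces in which every edge has length $1$. An edge path is \emph{reduced} if it does not backtrack, and $|p|$ denotes the length of a path $p$. The group $H_1$ of a graph is its group of finitely supported integer $1$-cycles.

Let $S$ be a finite set. Let $\Gamma=\bigsqcup_n\Gamma_n$ be a nonempty, finite or countable union of finite connected graphs, each of which contains a cycle. Suppose that the edges of $\Gamma$ are oriented and labelled by elements of $S$, and that no vertex has two outgoing edges, or two incoming edges, with the same label. Each edge path then spells a word in $S\cup S^{-1}$.

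A \emph{piece} is a reduced word that is spelled by two different paths in $\Gamma$. The labelling satisfies $C'(\lambda)$ if every piece that is spelled in $\Gamma_n$ is shorter than $\lambda$ times the girth of $\Gamma_n$. Let $N$ be the normal subgroup of the free group $F=F(S)$ generated by the words spelled by closed paths in $\Gamma$. We call $Q=F/N$ a \emph{graphical $C'(\lambda)$ group}. From now on, $\lambda=1/100$.

We may assume that every letter occurs in $\Gamma$. Indeed, for each missing letter we can attach to $\Gamma_1$ a pendant edge with that label. This changes neither $N$ nor the set of pieces.

Let $X$ be the Cayley graph of $Q$ with respect to $S$. A \emph{relator of type $n$} is a map $\Gamma_n\to X$ that preserves orientations and labels. Such a map is determined by the image of one vertex, and that image is arbitrary. Hence $Q$ acts simply transitively on the relators of each type. There are countably many relators, and their images cover $X$.

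\begin{theorem}[\cite{Ollivier,Gruber,GS}]\label{t:SC}
\leavevmode
\begin{enumerate}
\item Every relator is an isometric embedding.
\item Let $w$ be a nontrivial, cyclically reduced closed path in $X$. Then there are a simple cycle $r$ in the image of a relator and a common subpath $u$ of $r$ and a cyclic shift of $w$ such that $|u|>(1-3\lambda)|r|$.
\end{enumerate}
\end{theorem}

For (1), see \cite[Theorem 1]{Ollivier} and \cite[Lemma 2.15]{GS}. Part (2) is the graphical form of Greendlinger's lemma. By \cite[Lemma 2.13]{Gruber}, the path $w$ bounds a diagram whose faces are labelled by simple cycles of $\Gamma$ and whose interior arcs are pieces. The classical argument \cite[Chapter V, \S4]{LS} applies to any such diagram.

We identify a relator $R$ with its image and write $g_R$ for its girth. A reduced path that lies in two different relators comes from two different paths in $\Gamma$, so it spells a piece. Therefore
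\begin{equation}\label{piece}
|p|<\lambda g_R\quad\text{whenever $R\ne R'$ and $p$ is a reduced path in $R\cap R'$.}
\end{equation}

\section{Ordering the relators in a small cancellation group}\label{OrderSec}

Fix a relator $R_0$ that contains the vertex $1$. The \emph{level} of a relator $R$ is the least $k$ for which there are relators $R_0,R_1,\dots,R_k=R$, each meeting the next. It is finite because the relators cover the connected graph $X$. The levels of two relators that meet differ by at most $1$.

Enumerate the relators of each level. Order all relators first by level and then by this enumeration. This is a well-ordering. Put
\[
X_{<R}=\{1\}\cup\bigcup_{R'<R}R',\qquad X_{\le R}=X_{<R}\cup R,\qquad T_R=R\cap X_{<R}.
\]
The purpose of this section is to prove the following bound.

\begin{theorem}\label{Order}
For every relator $R$, the graph $T_R$ is a nonempty tree of diameter at most $g_R/25$.
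\end{theorem}

Orderings of this kind are used in proofs of the Cohen--Lyndon property \cite{CL,Arenas}, and they are related to the systolic geometry of the nerve of the relators \cite{OP}. Since we need the bound on the diameter, we give a direct proof.

\subsection{A preliminary lemma}

\begin{lemma}\label{polygon}
Let $A_1,\dots,A_m$ be distinct relators, and suppose that no relator meets more than $7$ of them. Let $w=s_1\cdots s_m$ be a closed edge path, where $s_i$ is a possibly trivial geodesic of $A_i$. Then $w$ is null-homotopic in the graph $X$.
\end{lemma}

\begin{proof}
Suppose not, and reduce $w$ cyclically. Each $s_i$ is reduced, so edges are only ever cancelled from its ends. We obtain a nontrivial, cyclically reduced path $w'=s_1'\cdots s_m'$, where $s_i'$ is empty or is a subpath of $s_i$. Apply Theorem~\ref{t:SC}(2) to $w'$. This gives a relator $A$, a simple cycle $r\subset A$ and a path $u$ with $|u|>(1-3\lambda)|r|$.

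The path $u$ is a concatenation of nontrivial subpaths of the $s_i'$, which we call its parts. Each index occurs at most once, except that the first and last parts may have the same index. Since $A$ meets at most $7$ of the $A_i$, there are at most $8$ parts. By \eqref{piece}, the parts with $A_i\neq A$ have total length at most $8\lambda|r|$.

Suppose that at most one part has $A_i=A$. Such a part is a geodesic of $A$ that lies on $r$, so its length is at most $|r|/2$. Thus $|u|\le(\frac12+8\lambda)|r|$, which is a contradiction.

Otherwise $A=A_i$ and $u=u_1u_2u_3$, where $u_1$ is a terminal subpath of $s_i'$ and $u_3$ is an initial subpath of $s_i'$. These two do not overlap, since $|u|\le|w'|$. The path $u_2$ lies in $A$ and joins the endpoints of the geodesic $s_i'$. Hence
\[
|u_1|+|u_3|\le|s_i'|\le|u_2|\le8\lambda|r|.
\]
This gives $|u|\le16\lambda|r|$, which is again a contradiction.
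\end{proof}

\subsection{Proof of Theorem~\ref{Order}}

\begin{proof}
We have $T_{R_0}=\{1\}$. Let $R$ have level $k\ge1$. It meets a relator of level $k-1$, so $T_R$ is nonempty. Fix vertices $a,b\in T_R$ and a geodesic $\sigma$ of $R$ from $b$ to $a$. We claim that
\begin{equation}\label{convex}
\sigma\subset T_R\qquad\text{and}\qquad|\sigma|\le4\lambda g_R.
\end{equation}

Choose relators $A,B<R$ with $a\in A$ and $b\in B$. Choose a chain of relators from $A$ to $R_0$ in which each member meets the next and the level drops by $1$ at each step. Choose such a chain from $B$ as well. All members of both chains precede $R$. Let $C$ be the first member of the first chain that belongs to the second. Following the first chain down to $C$ and the second one back up gives a cyclic sequence of distinct relators
\[
R,\ A,\ \dots,\ C,\ \dots,\ B,
\]
where $C$ is listed only once if it equals $A$ or $B$. By comparing levels, we see that any relator meets at most $3$ members of each chain. It therefore meets at most $7$ members of this sequence.

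Choose a vertex in each intersection of consecutive members, beginning with $a$ and ending with $b$. Join these vertices by geodesics in the corresponding relators, using $\sigma$ in $R$. By Lemma~\ref{polygon}, the resulting closed path lifts to a closed path in the universal cover of $X$, which is a tree. The lift of $\sigma$ is therefore covered by the lifts of the other geodesics.

Each of those lifts meets the lift of $\sigma$ in a segment, if at all. The segment projects to a reduced path in $R\cap R'$, where $R'<R$ is the corresponding member of a chain. By \eqref{piece}, its length is less than $\lambda g_R$. Only members of level $k$ or $k-1$ can meet $R$, and there are at most $4$ of them. This proves \eqref{convex}.

Thus $T_R$ is connected, and any two of its vertices are at distance at most $4\lambda g_R$ within $T_R$. If $T_R$ contained a cycle, it would contain one of length at most $8\lambda g_R+1$. It would also contain an edge, so that $1<\lambda g_R$ by \eqref{piece}. The cycle would then be shorter than $g_R$, which is impossible. Hence $T_R$ is a tree.
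\end{proof}

The ordering identifies the kernel of $\hE\to Q$. Let $\cE$ be the set of edges of $\Gamma$, and put
\[
\Lambda=H_1(\Gamma)=\bigoplus_nH_1(\Gamma_n)\subset\ell^1(\cE).
\]
The next statement is a form of the asphericity of graphical presentations \cite{Ollivier,Gruber}.

\begin{corollary}\label{homology}
We have $H_1(X)=\bigoplus_RH_1(R)$. Let $\tau:H_1(X)\to\Lambda$ be the homomorphism that identifies $H_1(R)$ with $H_1(\Gamma_n)$ for each relator $R$ of type $n$. Then $\tau$ is $Q$-invariant and induces an isomorphism $N/[F,N]\cong\Lambda$.
\end{corollary}

\begin{proof}
Let $\zeta\neq0$ be a cycle, and let $R$ be the first relator for which $\zeta$ is supported in $X_{\le R}$. The boundary of the part of $\zeta$ outside $X_{<R}$ is supported in $T_R$. Since $T_R$ is connected, this part can be completed within $T_R$ to a cycle of $R$. Subtracting that cycle from $\zeta$ leaves a cycle in $X_{<R}$. The process stops because the relators are well-ordered, so the groups $H_1(R)$ generate $H_1(X)$.

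If a finite sum of nonzero cycles $\zeta_R\in H_1(R)$ vanished, then the last of them would be supported in the tree $T_R$. Hence the sum is direct.

Finally, $N=\pi_1(X,1)$, and conjugation by $F$ induces the translation action of $Q$ on $N/[N,N]=H_1(X)$. Thus $N/[F,N]$ is the group of coinvariants of this action. It equals $\Lambda$ because $Q$ acts simply transitively on the relators of each type.
\end{proof}

We will regard $\Lambda$ as a central subgroup of $\hE$. Write $[\gamma]\in\hE$ for the element spelled by an edge path $\gamma$. If two edge paths $\gamma,\gamma'$ in $X$ have the same endpoints, then
\begin{equation}\label{central}
[\gamma]=\tau(\gamma-\gamma')\,[\gamma'].
\end{equation}
In particular, a closed path $r$ in $\Gamma$ spells its own class in $\Lambda$. That class therefore has word length at most $|r|$ in $\hE$.

\section{Using Theorem~\ref{Order} to prove Theorem~\ref{L1}}\label{L1Sec}

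We divide each relator into a tree-like collar around $T_R$ and a remaining core. One map, defined on $X$, will detect all distances except those within a core. A second map, defined only on $\hE$, will detect the rest.

\subsection{Preliminaries: retractions}

Fix a relator $R$ and a vertex $o\in T_R$. Put $h=g_R/10$, and let $t(x)$ be the distance in $R$ from $x$ to $T_R$. Here and below, points of a graph need not be vertices. The \emph{core} of $R$ is the set $\{x\in R:t(x)\ge h\}$.

The set $U=\{x\in R:t(x)\le2h\}$ is connected. By Theorem~\ref{Order}, it lies in the ball about $o$ of radius $2h+g_R/25<g_R/2$. Hence $U$ is a tree. For $x\in U$, let $J_x$ be the arc of $U$ from $T_R$ to $x$, and let $\pi(x)\in T_R$ be its initial point. The length of $J_x$ is $t(x)$, and $\pi$ is locally constant on $U\setminus T_R$. For $x,y\in U$,
\begin{equation}\label{tree}
\begin{aligned}
\|\one_{J_x}-\one_{J_y}\|_{L^1(R)}&\ge d(x,y)&&\text{if }\pi(x)=\pi(y),\\
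\|\one_{J_x}-\one_{J_y}\|_{L^1(R)}&=t(x)+t(y)&&\text{if }\pi(x)\ne\pi(y).
\end{aligned}
\end{equation}

Define $P_R:R\to T_R$ as follows. If $t(x)\le h$, then $P_R(x)$ is the point at the fraction $t(x)/h$ of the way from $\pi(x)$ to $o$ in $T_R$. On the core, $P_R=o$. This map is continuous and fixes $T_R$. Since $T_R$ has diameter at most $2h/5$,
\begin{equation}\label{contract}
P_R\text{ is $\tfrac12$-Lipschitz on each edge of $R$ that is not in }T_R,
\end{equation}
where $T_R$ carries its path metric. For the same reason,
\begin{equation}\label{move}
d(x,P_R(x))\le2t(x)\qquad\text{for all }x\in R.
\end{equation}
The contraction in \eqref{contract} is what keeps Lipschitz constants from accumulating in the two recursions below.

\subsection{Collars}

Let $V_R=\R\oplus_1L^1(R)$, and let $V$ be the $\ell^1$-sum of the spaces $V_R$. Let $\chi$ be the function that equals $1$ on $[0,h]$, equals $0$ on $[2h,\infty)$, and is affine in between. Define $\psi_R:R\to V_R$ by
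\[
\psi_R(x)=\big(t(x),\ \chi(t(x))\one_{J_x}\big),
\]
where the second coordinate is $0$ outside $U$. This map vanishes on $T_R$. As $x$ moves at unit speed, the first coordinate moves at speed at most $1$, and the second at speed at most $1+2h/h=3$. Thus $\psi_R$ is $4$-Lipschitz.

Define $\Psi:X\to V$ by recursion on the relators. Put $\Psi(1)=0$. Once $\Psi$ is defined on $X_{<R}$, set
\begin{equation}\label{Psi}
\Psi=\Psi\circ P_R+\psi_R\qquad\text{on }R.
\end{equation}
This agrees with the earlier definition on $T_R$. Note that the $V_R$-coordinate of $\Psi$ vanishes on $X_{<R}$.

\begin{proposition}\label{collars}
The map $\Psi$ is $8$-Lipschitz. For any $x,y\in X$, there are $x',y'\in X$ with
\[
d(x,x')+d(y,y')\le6\|\Psi(x)-\Psi(y)\|
\]
such that either $x'=y'$, or $x'$ and $y'$ lie in the core of one relator.
\end{proposition}

\begin{proof}
Suppose that $\Psi$ is $8$-Lipschitz on each edge of $X_{<R}$. By \eqref{contract} and \eqref{Psi}, its Lipschitz constant on each new edge is at most $8/2+4=8$. This proves the first claim.

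The second claim is trivial if $x=y$. We prove it by induction on the first relator $R$ with $x,y\in X_{\le R}$. Extend $P_R$ to $X_{<R}$ by the identity, and extend $t$ and $\psi_R$ by zero. Then \eqref{move} and \eqref{Psi} hold on $X_{\le R}$. With $\kappa=\|\psi_R(x)-\psi_R(y)\|$, we have
\[
\|\Psi(x)-\Psi(y)\|=\|\Psi(P_R(x))-\Psi(P_R(y))\|+\kappa.
\]
The claim holds for the points $P_R(x),P_R(y)\in X_{<R}$. By \eqref{move}, it therefore holds for $x,y$ whenever
\begin{equation}\label{enough}
t(x)+t(y)\le3\kappa.
\end{equation}

Assume that $t(x)\ge t(y)$. If $t(y)\ge h$, then both points lie in the core of $R$, and we take $x'=x$ and $y'=y$. If $t(x)\ge2t(y)$, then
\[
t(x)+t(y)\le3(t(x)-t(y))\le3\kappa,
\]
which is \eqref{enough}.

In the remaining case, $0<t(y)<h$ and $t(x)<2h$. Both points lie in $U$, and $\chi(t(y))=1$. Moreover,
\[
\big(1-\chi(t(x))\big)\,t(x)\le\frac{t(x)-t(y)}h\cdot2h=2(t(x)-t(y)).
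\]
It follows that
\[
\|\one_{J_x}-\one_{J_y}\|_{L^1(R)}\le\|\chi(t(x))\one_{J_x}-\one_{J_y}\|_{L^1(R)}+2(t(x)-t(y))\le2\kappa.
\]
Now use \eqref{tree}. If $\pi(x)=\pi(y)$, then $d(x,y)\le2\kappa$, and we take $x'=y'=y$. Otherwise $t(x)+t(y)\le2\kappa$, and \eqref{enough} holds.
\end{proof}

\subsection{Cores}

Identify each oriented edge with $[0,1]$. A \emph{form} on a graph assigns to each edge a Lipschitz map $[0,1]\to\ell^1(\cE)$, defined up to an additive constant. Its \emph{norm} is the supremum of the Lipschitz constants. We integrate a form along a piecewise linear path by adding its increments. The integral is unchanged by homotopies that fix the endpoints. A Lipschitz function $\varphi$ defines a form $d\varphi$. On a tree, every form of norm at most $L$ equals $d\varphi$ for an $L$-Lipschitz function $\varphi$.

Each relator $R$ carries a form $\omega_R$ of norm $1$, given by $s\mapsto s\delta_e$ on the edge that corresponds to $e\in\cE$. Its integral along an edge path is the corresponding $1$-chain of $\Gamma$.

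The next lemma says that the class of the extension $\hE$, with coefficients in $\ell^1(\cE)$, has a bounded primitive on $X$. For real classes of this kind in small cancellation groups, see \cite{FS}. We also need to prescribe the primitive on the cores.

\begin{lemma}\label{form}
There is a form $\alpha$ on $X$ of norm at most $3$ with the following property. If $\eta$ is a path in a relator $R$ that is closed or has both endpoints in the core of $R$, then
\[
\int_\eta\alpha=\int_\eta\omega_R.
\]
In particular, $\int_\zeta\alpha=\tau(\zeta)$ for all $\zeta\in H_1(X)$.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ has been defined on $X_{<R}$ with norm at most $3$. On the tree $T_R$, write $\alpha-\omega_R=d\varphi$, where $\varphi$ is $4$-Lipschitz. Set
\[
\alpha=\omega_R+d(\varphi\circ P_R)\qquad\text{on }R.
\]
This agrees with the earlier definition on $T_R$. By \eqref{contract}, its norm on the new edges is at most $1+4/2=3$. The stated property holds because $\varphi\circ P_R$ is constant on the core. The last assertion follows from Corollary~\ref{homology}.
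\end{proof}

Write $\bar g\in Q$ for the image of $g\in\hE$. Define $\Phi:\hE\to\ell^1(\cE)$ by
\[
\Phi(g)=\int_\gamma\alpha,
\]
where $\gamma$ is any edge path in $X$ that starts at $1$ and has $[\gamma]=g$. By \eqref{central} and Lemma~\ref{form}, this map is well defined and $3$-Lipschitz, and
\begin{equation}\label{equivariant}
\Phi(kg)=\Phi(g)+k\qquad\text{for all }k\in\Lambda,\ g\in\hE.
\end{equation}

\begin{proposition}\label{cores}
Let $g,g'\in\hE$, and put $K=\|\Psi(\bar g)-\Psi(\bar g')\|$. There is a vector $z\in\ell^1(\cE)$ with integer coordinates such that
\[
d(g,g')\le\|z\|_1+6K+1\qquad\text{and}\qquad\|\Phi(g')-\Phi(g)-z\|_1\le18K+1.
\]
\end{proposition}

\begin{proof}
Put $x=\bar g$ and $y=\bar g'$. Let $\gamma$ be an edge path from $x$ to $y$ with $[\gamma]=g^{-1}g'$. Then $\Phi(g')-\Phi(g)=\int_\gamma\alpha$.

Take $x',y'$ from Proposition~\ref{collars}. If $x'=y'$, let $R$ be any relator that contains this point. Otherwise, let $R$ be a relator whose core contains both points. Let $x'',y''$ be vertices of $R$ within distance $1/2$ of $x',y'$ respectively, and let $\eta$ be an edge path in $R$ from $x''$ to $y''$.

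Let $\beta_1$ run from $x$ to $x'$ along a geodesic of $X$, and then to $x''$ along a geodesic of $R$. Let $\beta_2$ run in the same way from $y''$ through $y'$ to $y$. Then $|\beta_1|+|\beta_2|\le6K+1$. Both paths join vertices, so they are homotopic to edge paths that are no longer. We use those edge paths when we speak of their chains and labels. Set
\[
\zeta=\tau(\gamma-\beta_1\eta\beta_2)\in\Lambda,\qquad z=\zeta+\int_\eta\omega_R.
\]

By Lemma~\ref{form}, $\int_\gamma\alpha=\zeta+\int_{\beta_1\eta\beta_2}\alpha$. On the portion of $\beta_1\eta\beta_2$ from $x'$ to $y'$, the same lemma lets us replace $\alpha$ by $\omega_R$. That portion consists of $\eta$ and two segments of total length at most $1$. The rest of the path has length at most $6K$. Since $\omega_R$ has norm $1$ and $\alpha$ has norm at most $3$, the second inequality follows.

For the first inequality, regard $\eta$ as a path in $\Gamma$. Then $z$ is an integer $1$-chain of $\Gamma$ with the same boundary as $\eta$. Decompose this integer flow as
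\[
z=\eta_0+r_1+\dots+r_m,\qquad|\eta_0|+|r_1|+\dots+|r_m|=\|z\|_1,
\]
where $\eta_0$ is an edge path with the same endpoints as $\eta$ and the $r_i$ are closed edge paths in $\Gamma$. The path $\eta_0$ lies in the same component of $\Gamma$ as $\eta$, so we may regard it as a path in $R$. We have
\[
\tau(\gamma-\beta_1\eta_0\beta_2)=\zeta+\eta-\eta_0=r_1+\dots+r_m.
\]
By \eqref{central}, $g^{-1}g'=[r_1]\cdots[r_m]\,[\beta_1\eta_0\beta_2]$. This is a word of length at most $\|z\|_1+6K+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{L1}]
Consider the map
\[
\Theta(g)=\big(\Phi(g),\ \Psi(\bar g),\ \delta_g\big)\in\ell^1(\cE)\oplus_1V\oplus_1\ell^1(\hE).
\]
Its target is isometric to a subspace of $L^1$, and its Lipschitz constant is at most $3+8+2=13$. For $g\ne g'$, Proposition~\ref{cores} gives
\[
d(g,g')\le\|\Phi(g)-\Phi(g')\|_1+24K+2\le24\|\Theta(g)-\Theta(g')\|.
\]
The distortion is thus at most $13\cdot24=312$.
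\end{proof}

\section{Cyclic kernels}\label{CyclicSec}

To prove Theorem~\ref{Main}, we divide $\hE$ by a subgroup $\Lambda_0\subset\Lambda$ with $\Lambda/\Lambda_0\cong\Z$. Put $\cH=\ell^2(\cE)$. By \eqref{equivariant}, $\Phi$ descends to a map into the flat quotient $\cH/\Lambda_0$. Flat tori need not embed in Hilbert space with bounded distortion \cite{KN}, but those with an almost orthogonal basis do (compare \cite{HR}). We will choose $\Lambda_0$ to have such a basis.

\begin{lemma}\label{torus}
There are a subgroup $\Lambda_0\subset\Lambda$ with $\Lambda/\Lambda_0\cong\Z$ and a map $W$ from $\cH$ to a separable Hilbert space such that
\[
\tfrac13\dist(\xi-\xi',\Lambda_0)\le\|W(\xi)-W(\xi')\|\le2\dist(\xi-\xi',\Lambda_0)\qquad\text{for all }\xi,\xi'\in\cH.
\]
\end{lemma}

\begin{proof}
The fundamental cycles of a spanning forest of $\Gamma$ form a basis $b_1,b_2,\dots$ of $\Lambda$ that is linearly independent over $\R$. It is nonempty and may be finite. We will choose positive integers $M_i$ and put
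\[
k_i=b_{i+1}-M_ib_i
\]
whenever $b_{i+1}$ exists. Let $\Lambda_0$ be the group generated by the $k_i$. Since $b_1,k_1,k_2,\dots$ is again a basis of $\Lambda$, we have $\Lambda/\Lambda_0\cong\Z$.

Let $v_i\ne0$ be the component of $k_i$ orthogonal to the real span of $k_1,\dots,k_{i-1}$. Modulo that span, $b_i$ equals $M_1\cdots M_{i-1}b_1$, which is not zero. Hence $\|v_i\|\to\infty$ as $M_i\to\infty$, and we can choose the $M_i$ in turn so that
\[
\|v_i\|\ge2^i\sum_{j<i}\|v_j\|.
\]
Subtracting suitable integer multiples of $k_{i-1},\dots,k_1$ from $k_i$, in that order, gives a vector
\[
k_i'=v_i+\sum_{j<i}\mu_{ij}v_j,\qquad|\mu_{ij}|\le\tfrac12.
\]
The $k_i'$ form a basis of $\Lambda_0$, and $\|k_i'-v_i\|\le2^{-i-1}\|v_i\|$.

Let $A$ be the operator on $\cH$ that sends $v_i$ to $k_i'$ and fixes the orthogonal complement of the $v_i$. Then $\|A-I\|\le\sum_i2^{-i-1}\le\frac12$. So $A$ is invertible, and it maps $\Lambda_1=\bigoplus_i\Z v_i$ onto $\Lambda_0$. It follows that
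\begin{equation}\label{straighten}
\tfrac23\dist(\xi,\Lambda_0)\le\dist(A^{-1}\xi,\Lambda_1)\le2\dist(\xi,\Lambda_0).
\end{equation}

Write $\xi=\xi^\perp+\sum_j\xi_jv_j$, where $\xi^\perp$ is orthogonal to all $v_j$, and define
\[
W_1(\xi)=\Big(\xi^\perp,\ \Big(\tfrac{\|v_j\|}{2\pi}\big(e^{2\pi\sqrt{-1}\,\xi_j}-1\big)\Big)_j\Big).
\]
Comparing chords with arcs in each circle gives
\[
\tfrac2\pi\dist(\xi-\xi',\Lambda_1)\le\|W_1(\xi)-W_1(\xi')\|\le\dist(\xi-\xi',\Lambda_1).
\]
By \eqref{straighten} and the inequality $\frac4{3\pi}>\frac13$, the map $W=W_1\circ A^{-1}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We first rewrite Proposition~\ref{cores} in terms of the norm of $\cH$. For an integer $m$ and a real number $a$,
\[
|m|\le4a^2+2|a-m|.
\]
This is clear if $|a-m|\ge|m|/2$, and otherwise $4a^2\ge m^2\ge|m|$. Apply it to the coordinates of $z$ and $\Phi(g')-\Phi(g)$. We obtain
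\[
\|z\|_1\le4\|\Phi(g')-\Phi(g)\|_2^2+36K+2,
\]
and hence
\begin{equation}\label{quadratic}
d(g,g')\le4\|\Phi(g')-\Phi(g)\|_2^2+42K+3\qquad\text{for all }g,g'\in\hE.
\end{equation}

Take $\Lambda_0$ and $W$ from Lemma~\ref{torus}, and put $E=\hE/\Lambda_0$. This is a central extension of $Q$ by $\Z$, and it is generated by the image of $S$. Let $x,y\in E$ have lifts $g,g'\in\hE$. For $k\in\Lambda_0$, replacing $g'$ by $kg'$ leaves $K$ unchanged and adds $k$ to $\Phi(g')$. Also, $d(x,y)\le d(g,kg')$. Taking the infimum over $k$ in \eqref{quadratic} therefore gives
\begin{equation}\label{descended}
d(x,y)\le36\|W(\Phi(g))-W(\Phi(g'))\|^2+42K+3.
\end{equation}

Since $V$ is a separable $L^1$ space, there is a map $B$ from $V$ to a separable Hilbert space with $\|B(v)-B(v')\|^2=\|v-v'\|$. For example, let $B(v)$ be the indicator function of the region between the graphs of $0$ and $v$. Define
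\[
f_0(x)=\big(W(\Phi(g)),\ B(\Psi(\bar g)),\ \delta_x\big),
\]
where $\delta_x\in\ell^2(E)$ and the three coordinates are orthogonal. This does not depend on the lift $g$, because $W$ is $\Lambda_0$-periodic.

Adjacent elements $x,y$ have adjacent lifts, so
\[
\|f_0(x)-f_0(y)\|^2\le(2\cdot3)^2+8+2<49.
\]
Thus $f_0$ is $7$-Lipschitz. For $x\ne y$, inequality \eqref{descended} gives $d(x,y)\le42\|f_0(x)-f_0(y)\|^2$. Since $7\sqrt{42}<50$, the map $f=f_0/7$ satisfies both bounds in the theorem.
\end{proof}

\section{Monsters and property A}\label{MonsterSec}

A group $G$ with a finite generating set $S$ has \emph{property A} if, for every $\varepsilon>0$, there are a finite set $D\subset G$ and probability measures $(\mu_x)_{x\in G}$ on $G$ such that $\mu_x$ is supported in $xD$ and
\[
\|\mu_x-\mu_{xs}\|_1\le\varepsilon\qquad\text{for all }x\in G,\ s\in S.
\]
The following fact is well known. We include its short proof.

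\begin{lemma}\label{propA}
If $G$ has property A and $Z$ is a central subgroup, then $G/Z$ has property A.
\end{lemma}

\begin{proof}
Fix an invariant mean on the abelian group $Z$. Let $\nu_x(y)$ be the mean of the function $z\mapsto\mu_{zx}(zy)$. Since $D$ is finite, $\nu_x$ is a probability measure supported in $xD$, and $\|\nu_x-\nu_{xs}\|_1\le\varepsilon$. Invariance gives $\nu_{zx}(zy)=\nu_x(y)$ for all $z\in Z$. The image of $\nu_x$ in $G/Z$ therefore depends only on $xZ$, and these images have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Monster}]
We begin with the last assertion. A group with Hilbert compression greater than $1/2$ has property A by Theorem~\ref{t:GK}. Its central quotients have property A by Lemma~\ref{propA}, so they are coarsely embeddable \cite{Yu}.

Next, the Ramanujan graphs of a fixed degree from \cite{LPS} form an expander. Their girths and diameters are both comparable to the logarithm of the number of vertices. Theorem~\ref{t:Osajda}, with $\lambda=1/100$, gives a group $Q=F/N$ whose Cayley graph contains infinitely many of them isometrically. Such a group is not coarsely embeddable (see \cite{Gromov,NY}), and so it does not have property A.

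Let $E$ be the extension of $Q$ given by Theorem~\ref{Main}, and let $Z$ be its kernel. Then (2) holds, and (3) follows from Lemma~\ref{propA}. The Hilbert compression of $E$ is at least $1/2$ by Theorem~\ref{Main}. It is at most $1/2$ by (3) and Theorem~\ref{t:GK}. This proves (1).

Finally, $F/[F,N]$ has a bi-Lipschitz embedding in $L^1$ by Theorem~\ref{L1}. It does not have property A, by Lemma~\ref{propA}.
\end{proof}

\end{document}
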